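\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

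\title[Control of the cubic NLS on measurable sets]
{The cubic Schr\"odinger equation on $\T^2$ with control on products of measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cubic Schr\"odinger equation on the two-dimensional torus, focusing or
defocusing, is globally exactly controllable by forces supported in $E\times F$, where the set
of times $E$ and the set of positions $F$ are measurable sets of positive measure. Any two states
in $H^s$, $s>0$, can be joined within the time interval spanned by $E$, however short. Such
forces may destroy all Sobolev regularity, while $L^2$ is critical for the equation. We therefore
solve the problem in spaces built on Zygmund's inequality, in which a rough cutoff is estimated
through its $L^2$ norm.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

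This paper concerns the control of the cubic nonlinear Schr\"odinger equation (NLS) on the torus
$\T^2=(\R/2\pi\Z)^2$,
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u=\sigma|u|^2u+\one_{E\times F}\,h,\qquad (t,x)\in[0,T]\times\T^2 .
\end{equation}
Here $\sigma=\pm1$, the function $h$ is the control, and $E\subset[0,T]$ and $F\subset\T^2$ are
measurable sets of positive measure.

For $h=0$, Bourgain \cite{Bou93} proved local well-posedness in $H^s(\T^2)$ for every $s>0$. The
space $L^2$ is critical. There the $L^4$ Strichartz estimate fails \cite{TT01}, and no smooth
solution map exists, even for small data \cite{Kis14}.

Control from open sets has been studied extensively; see the survey \cite{Lau14}. Rosier and
Zhang \cite{RZ10} obtained exact controllability near zero from any nonempty open subset of the
torus. For large data, Dehman, G\'erard and Lebeau \cite{DGL06} treated the defocusing equation
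on surfaces under the geometric control condition and a unique continuation hypothesis, which
Loyola \cite{Loy25} later removed. Le Balc'h and Martin \cite{LBM25} proved uniform global
stabilization on tori under geometric assumptions on the damping region. These large-data
results go through stabilization, and the control time depends on the size of the data. For
globally Lipschitz and logarithmic nonlinearities on bounded domains, see \cite{ZL26}.

\subsection{Controllability from rough sets}

Controllability of the linear Schr\"odinger equation on $\T^2$ does not require the control region
to have an interior point. Jaffard's theorem for open sets \cite{Jaf90} was extended to
$(0,T)\times F$ by Burq and Zworski \cite{BZ19}, following \cite{BBZ13}, and then to $E\times F$
by Burq and Zhu \cite{BZ25}.

On the nonlinear side, Niu, Wang and Xiang \cite{NWX25} proved local controllability of the KdV
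equation on the circle from $E\times F$. Their method has two stages. First, high frequencies are
almost orthogonal on a measurable set, because the Fourier coefficients of its indicator
function are square summable; this idea comes from Zygmund \cite{Zyg72}. Then the remaining
frequencies are added one at a time by means of small translations of the set, as in the proof of
Miheev's theorem \cite{Mih75,BD06}.

One is led to ask whether the nonlinear equation \eqref{eq:nls} is controllable from the same sets
$E\times F$ as the linear one. We know of no published result of this kind when $F$ has empty
interior, even for small data. Two obstacles stand in the way.
\begin{enumerate}
\item A force supported in $E\times F$ need not keep the solution in any $H^s$ with $s>0$; see
Remark \ref{rem:loss}. This is harmless for KdV, which can be solved by iteration in $L^2$. For
\eqref{eq:nls} it leaves us at the critical regularity, where iteration fails.
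\item Large data are not a perturbation of the linear problem. Stabilization is not available
either: $F$ need not satisfy any geometric condition, $T$ may be small, and free solutions may
blow up.
\end{enumerate}

\subsection{Main result}

Solutions are understood in the sense of Definition \ref{def:sol}. They belong to
$C([0,T];L^2(\T^2))\cap L^4((0,T)\times\T^2)$ and satisfy \eqref{eq:nls} as distributions. They
are uniquely determined by $u(0)$ and $h$, and they include Bourgain's solutions.

\begin{theorem}\label{thm:main}
Let $T>0$, $s>0$ and $\sigma=\pm1$. Let $E\subset[0,T]$ and $F\subset\T^2$ be measurable sets of
positive measure, with $\operatorname{ess\,inf}E=0$ and $\operatorname{ess\,sup}E=T$. Then for all
$u_0,u_1\in H^s(\T^2)$ there is $h\in L^2((0,T)\times\T^2)$ such that the solution of
\eqref{eq:nls} with $u(0)=u_0$ exists on $[0,T]$ and satisfies $u(T)=u_1$. The control can be
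chosen bounded in $L^2$ as $(u_0,u_1)$ ranges over a bounded subset of $H^s\times H^s$.
\end{theorem}

\begin{remark}
The condition on the endpoints of $E$ only prevents blow-up before the control starts or after it
stops. For a general $E$, apply the theorem between $t_-=\operatorname{ess\,inf}E$ and
$t_+=\operatorname{ess\,sup}E$. Then $u_0$ can be steered to $u_1$ whenever the free solution from
$u_0$ exists on $[0,t_-]$ and the backward free solution from $u_1$ exists on $[t_+,T]$. By
\cite{Bou93}, this always holds if $\sigma=1$ and $s\ge1$.
\end{remark}

\begin{remark}
The proof uses the dimension and the product structure of the control region. We make no claim
for $\T^d$ with $d\ge3$, or for space-time sets that contain no product of positive measure.
\end{remark}

\subsection{Strategy of the proof}

\subsubsection*{Step 1: observability}
In Section \ref{sec:obs} we prove an $L^4$ Strichartz estimate for waves whose energies $|k|^2$
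lie in an interval of length $L$. The loss is $L^\varepsilon$, wherever the interval is located.
We then obtain linear observability from $E\times F$. That inequality is due to Burq and Zhu
\cite{BZ25}. To be self-contained, we derive it from the scheme of \cite{NWX25}, together with an
induction on dimension in the spirit of \cite{Con76,BZ25}.

\subsubsection*{Step 2: the control operator}
In Section \ref{sec:lin} we replace Sobolev spaces by $\ell^1$ sums of pieces localized in such
intervals, each weighted by a small power of the length of its interval. Multiplication by
$\one_F(x)$ does not move time frequencies. Multiplication by $\one_E(t)$ does, but the
Cauchy--Schwarz and Plancherel argument behind the high-frequency estimate of \cite{NWX25} makes
the resulting pieces summable (Lemma \ref{lem:rough}). This has two consequences. The linear
control operator is bounded in the new spaces, and a force supported in $E\times F$ can drive a
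single generic high mode with an arbitrarily small effect on all the others.

\subsubsection*{Step 3: the nonlinear equation}
In Section \ref{sec:nonlin} we write $u_0$ as a trigonometric polynomial plus a small remainder,
and remove the modes of the polynomial one at a time. Each of them is a vertex of a rectangle
whose other three vertices are generic high frequencies. We excite these three modes for a short
time, and their resonant interaction cancels the fourth. A fixed point argument then corrects the
remainder and all the errors.

\subsection{Relation to classical methods}

Reaching new modes through the nonlinearity is the idea of Agrachev and Sarychev \cite{AS05}.
Sarychev \cite{Sar12} applied it to the cubic NLS on $\T^2$ and obtained approximate
controllability by forces acting on finitely many Fourier modes, hence on the whole torus. The
transfer of energy along resonant rectangles is also the mechanism of \cite{CKSTT10,CDS10}. Our
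function spaces are atomic variants of those of \cite{Bou93}, and the cubic term is estimated
through a bilinear $L^2$ bound as in \cite{BGT05}. The usual route to the control operator for NLS
relies on a smooth cutoff and commutator estimates \cite{Lau14}. We use instead an approximation
by band operators, whose inverses are estimated in the manner of \cite{DMS84}.

\section{Observability from products of measurable sets}\label{sec:obs}

Tori carry their normalized measures, and the time circle is identified with $[0,2\pi)$. We write
$S(t)=e^{it\Delta}$ and $\jb y=1+|y|$. Functions on $\T^3=\T_t\times\T^2_x$ are expanded as
\[
u=\sum_{(n,k)\in\Z\times\Z^2}\widehat u(n,k)\,e_{n,k},\qquad e_{n,k}(t,x)=e^{i(k\cdot x-nt)},
\]
and functions of $t$ alone as $g=\sum_n\widehat g(n)e^{-int}$. The free waves $S(t)\varphi$,
$\varphi\in L^2(\T^2)$, are the elements of $L^2(\T^3)$ with spectrum in
$\Sigma=\{(|k|^2,k):k\in\Z^2\}$. For $k\in\Z^2$ we abbreviate $e_{|k|^2,k}$ to $e_k$.

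A \emph{window} is a nonempty finite interval $I\subset\Z$, and its length $|I|$ is its
cardinality. We denote by $P_I$ the projection onto the time frequencies $n\in I$, and by $\Pi_I$
the projection onto the spatial frequencies with $|k|^2\in I$.

\subsection{Strichartz estimates}

The first lemma combines the counting arguments of Zygmund \cite{Zyg74} and Bourgain
\cite{Bou93}. For $|I|=1$ it is Zygmund's inequality.

\begin{lemma}\label{lem:str}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all windows $I$ and all
$\varphi\in L^2(\T^2)$,
\begin{align}
\|S(t)\Pi_I\varphi\|_{L^4(\T^3)}&\le C_\varepsilon|I|^{\varepsilon}\|\varphi\|_{L^2},
\label{eq:str}\\
\|\Pi_I\varphi\|_{L^4(\T^2)}&\le C_\varepsilon|I|^{\frac14+\varepsilon}\|\varphi\|_{L^2}.
\label{eq:cluster}
\end{align}
\end{lemma}

\begin{proof}
Let $L=|I|$ and $\varphi=\Pi_I\varphi$. The Fourier coefficient of $(S(t)\varphi)^2$ at $(n,q)$ is
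the sum of $\widehat\varphi(k)\widehat\varphi(l)$ over the pairs with
\[
k+l=q,\qquad |k|^2+|l|^2=n,\qquad |k|^2,|l|^2\in I.
\]
For $q=0$ its modulus is at most $\sum_{2|k|^2=n}|\widehat\varphi(k)|^2$, and the squares of these
numbers add up to at most $\|\varphi\|_{L^2}^4$.

For $q\ne0$ a pair $(k,l)$ is determined by the integers $y_1=q\cdot(k-l)=|k|^2-|l|^2$ and
$y_2=\det(q,k-l)$. They satisfy
\[
|y_1|<L,\qquad y_1^2+y_2^2=A:=|q|^2(2n-|q|^2).
\]
If $A\le L^4$, the divisor bound leaves $O_\varepsilon(L^\varepsilon)$ solutions. If $A>L^4$, then
$0\le\sqrt A-|y_2|\le L^2/\sqrt A<1$, so $|y_2|$ is determined and there are at most four
solutions. By Cauchy--Schwarz and Plancherel,
$\|(S(t)\varphi)^2\|_{L^2}^2\lesssim_\varepsilon L^\varepsilon\|\varphi\|_{L^2}^4$, which gives
\eqref{eq:str}.

For fixed $x$, the function $t\mapsto(S(t)\varphi(x))^2$ has fewer than $2L$ frequencies. Hence
$|\varphi(x)|^4\le2L\|S(\cdot)\varphi(x)\|_{L^4(\T)}^4$. Integrating in $x$ gives
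\eqref{eq:cluster}.
\end{proof}

\subsection{The observability inequality}

In the rest of this section, $G=E_0\times F$, where $E_0\subset\T$ and $F\subset\T^2$ have positive
measure. For $\Lambda\subset\Sigma$ let $L^2_\Lambda$ be the space of functions in $L^2(\T^3)$
with spectrum in $\Lambda$, and set
\[
c(\Lambda)=\inf\Big\{\int_G|f|^2: f\in L^2_\Lambda,\ \|f\|_{L^2}=1\Big\},\qquad c(\emptyset)=1.
\]
Two subsets of $\Sigma$ that are translates of each other in $\Z^3$ have the same constant.

\begin{proposition}[Burq--Zhu]\label{prop:obs}
We have $c(\Sigma)>0$.
\end{proposition}

Both stages of the proof use the stability of the observation under translations.

\begin{lemma}\label{lem:trans}
For $\zeta\in\T^3$ let $\omega(\zeta)$ be the supremum of $\int_{G\triangle(G-\zeta)}|f|^2$ over
the unit ball of $L^2_\Sigma$. Then $\omega(\zeta)\to0$ as $\zeta\to0$.
\end{lemma}

\begin{proof}
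Write $\zeta=(\zeta_0,\zeta')$, $E'=E_0\triangle(E_0-\zeta_0)$ and $F'=F\triangle(F-\zeta')$. Then
$G\triangle(G-\zeta)\subset(E'\times\T^2)\cup(\T\times F')$. Let $f=S(t)\varphi$ have norm one. By
conservation of mass, the first set contributes $|E'|$. By orthogonality in time and
\eqref{eq:cluster}, the second contributes
$\sum_n\int_{F'}|\Pi_{\{n\}}\varphi|^2\lesssim|F'|^{1/2}$. Both $|E'|$ and $|F'|$ tend to zero.
\end{proof}

\subsubsection{High-frequency estimates}
The next lemma reduces observability to pieces of $\Sigma$ of bounded diameter. At high frequency
such pieces lie in proper affine subspaces.

\begin{lemma}\label{lem:loc}
For every $\eta>0$ there is an integer $L$ such that, for all $\Lambda\subset\Sigma$,
\[
c(\Lambda)\ge\inf_Qc(\Lambda\cap Q)-\eta,
\]
where $Q$ runs over the translates of $\{1,\dots,L\}^3$ in $\Z^3$.
\end{lemma}

\begin{proof}
Let $\Phi_L$ be the Fej\'er kernel on $\T^3$ with
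$\widehat\Phi_L(\lambda)=\prod_{j=1}^3(1-|\lambda_j|/L)_+$. Exactly
$L^3\widehat\Phi_L(\lambda-\lambda')$ of the cubes $Q$ contain both $\lambda$ and $\lambda'$. Let
$f\in L^2_\Lambda$ have norm one, and let $f_Q$ be its part with spectrum in $Q$. Then
$L^{-3}\sum_Q\|f_Q\|_{L^2}^2=1$, and
\[
L^{-3}\sum_Q\int_G|f_Q|^2=\int_{\T^3}(\one_G*\Phi_L)|f|^2
\le\int_G|f|^2+\int_{\T^3}\Phi_L\,\omega .
\]
The last integral tends to zero as $L\to\infty$, by Lemma \ref{lem:trans} and because
$\omega\le1$.
\end{proof}

\subsubsection{Low-frequency analysis}
The following is the augmented observability lemma of \cite{NWX25}; see also \cite{BD06}.

\begin{lemma}\label{lem:aug}
If $\Lambda\subset\Sigma$, $c(\Lambda)>0$ and $\lambda\in\Sigma\setminus\Lambda$, then
$c(\Lambda\cup\{\lambda\})>0$.
\end{lemma}

\begin{proof}
Restriction to $G$ maps $L^2_\Lambda$ isomorphically onto a closed subspace of $L^2(G)$. It
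suffices to show that this subspace does not contain the character $e_\lambda$. Suppose that
$f\in L^2_\Lambda$ equals $e_\lambda$ almost everywhere on $G$. Then
$f_\zeta=f(\cdot+\zeta)-e_\lambda(\zeta)f$ belongs to $L^2_\Lambda$ and vanishes on
$G\cap(G-\zeta)$. Therefore
\[
c(\Lambda)\|f_\zeta\|_{L^2}^2\le\int_G|f_\zeta|^2\le\omega(\zeta)\|f_\zeta\|_{L^2}^2,
\]
and $f_\zeta=0$ for all small $\zeta$. Thus
$(e_{\lambda'}(\zeta)-e_\lambda(\zeta))\widehat f(\lambda')=0$ for all $\lambda'\in\Lambda$ and
all small $\zeta$. This forces $f=0$, which contradicts $|f|=1$ on $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obs}]
Let $c_j$ be the infimum of $c(\Sigma\cap V)$ over the affine subspaces $V\subset\R^3$ of
dimension at most $j$. Then $c_0=|G|>0$ and $c_3=c(\Sigma)$. Assume that $c_{j-1}>0$, and take $L$
from Lemma \ref{lem:loc} with $\eta=c_{j-1}/2$.

Let $\dim V=j$ and $\Lambda=\Sigma\cap V$. Call $\lambda_0\in\Lambda$ \emph{exceptional} if there
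are $\lambda_1,\dots,\lambda_j\in\Lambda$ with $|\lambda_l-\lambda_0|_\infty<L$ such that
$\lambda_0,\dots,\lambda_j$ affinely span $V$. Let $\Lambda'$ be the set of the other points of
$\Lambda$. No set $\Lambda'\cap Q$ spans $V$, so Lemma \ref{lem:loc} gives
\begin{equation}\label{eq:high}
c(\Lambda')\ge c_{j-1}/2 .
\end{equation}

Let $\lambda_0=(|k_0|^2,k_0)$ be exceptional. Write $\lambda_l-\lambda_0=(n_l,p_l)$, and let $W$
be the linear span of these $j$ vectors. Then
\[
\Lambda-\lambda_0=\{(n,p)\in W\cap\Z^3: n-2k_0\cdot p=|p|^2\}.
\]
On $W$, the linear form $n-2k_0\cdot p$ is determined by its values $|p_l|^2$ at the vectors
$(n_l,p_l)$. Hence $\Lambda-\lambda_0$ depends only on the tuple $(n_l,p_l)_{1\le l\le j}$, for
which there are finitely many possibilities. In particular, the sets $\Lambda$ having an
exceptional point form finitely many classes under translation.

If two exceptional points of $\Lambda$ had the same tuple, $\Lambda$ would be invariant under a
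nonzero translation. This is impossible, since a line meets $\Sigma$ in at most two points. So
$\Lambda\setminus\Lambda'$ is finite, and $c(\Lambda)>0$ by \eqref{eq:high} and Lemma
\ref{lem:aug}. Outside finitely many classes we have $\Lambda=\Lambda'$, and \eqref{eq:high}
applies directly. Therefore $c_j>0$.
\end{proof}

\section{The linearized system in the rough setting}\label{sec:lin}

From now on $s,T,E,F$ are as in Theorem \ref{thm:main}. We fix
\begin{equation}\label{eq:param}
0<r<\min\Big(\frac s2,\frac1{30}\Big),\quad b=\frac12-\frac r4,\quad
\tau=\min\Big(1,\frac T2\Big),\quad E_0=E\cap[0,\tau],\quad G=E_0\times F .
\end{equation}
Implicit constants may depend on these quantities.

\subsection{Function spaces}

For $\beta\in\R$, the periodic Bourgain space $X^\beta$ has the norm
\[
\|u\|_{X^\beta}^2=\sum_{n,k}\jb{n-|k|^2}^{2\beta}|\widehat u(n,k)|^2
=\|S(-t)u\|^2_{H^\beta(\T;L^2(\T^2))}.
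\]

\begin{definition}\label{def:spaces}
The spaces $\cB\subset L^2(\T^2)$ and $\cX^\beta\subset X^\beta$ are defined by the norms
\begin{align*}
\|\varphi\|_{\cB}&=\inf\Big\{\sum_j|I_j|^r\|\varphi_j\|_{L^2}:\
\varphi=\sum_j\varphi_j,\ \varphi_j=\Pi_{I_j}\varphi_j\Big\},\\
\|u\|_{\cX^\beta}&=\inf\Big\{\sum_j|I_j|^r\|u_j\|_{X^\beta}:\
u=\sum_ju_j,\ u_j=P_{I_j}u_j\Big\},
\end{align*}
where $(I_j)$ is any sequence of windows. We call the summands \emph{atoms}.
\end{definition}

These are Banach spaces in which trigonometric polynomials are dense. A linear or multilinear map
that is continuous on the ambient spaces can be estimated atom by atom. Dyadic windows show that
$H^{s'}\subset\cB$ for $s'>2r$, so the embedding $H^s\subset\cB$ is compact. For fixed $t$, the
operator $S(t)$ is an isometry of $\cB$. Since multiplication by a function of $x$ commutes with
$P_I$, we also have
\begin{equation}\label{eq:free}
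\|S(t)\varphi\|_{\cX^b}\le\|\varphi\|_{\cB},\qquad
\|\one_FS(t)\varphi\|_{\cX^0}\le\|\varphi\|_{\cB}.
\end{equation}
Multiplication by $e^{-int}$ has norm at most $\jb n^b$ on $\cX^b$. Hence smooth functions of $t$
are bounded multipliers of $\cX^b$.

\subsection{Rough forces}

For $f\in L^2(\T^3)$ let
\[
\cT f=\sum_k\widehat f(|k|^2,k)e^{ik\cdot x}=\frac1{2\pi}\int_0^{2\pi}S(-t)f(t)\dd t .
\]
The next lemma is the basic estimate of the paper. It requires no regularity of $g$.

\begin{lemma}\label{lem:rough}
Let $I$ be a window and $I_j=I+j|I|$ for $j\in\Z$. If $V=P_IV\in L^2(\T^3)$ and
$g=g(t)\in L^\infty(\T)$, then, uniformly in $I$,
\[
\sum_j\|P_{I_j}(gV)\|_{X^{b-1}}+\sum_j\|\Pi_{I_j}\cT(gV)\|_{L^2}
\lesssim\|g\|_{L^2}\|V\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Define $\gamma_j,v_k\ge0$ by
\[
\gamma_j^2=\sum_{n\in I_j-I}|\widehat g(n)|^2,\qquad v_k^2=\sum_{n\in I}|\widehat V(n,k)|^2 .
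\]
An integer lies in at most two of the sets $I_j-I$, so $\sum_j\gamma_j^2\le2\|g\|_{L^2}^2$. Also
$\sum_kv_k^2=\|V\|_{L^2}^2$. By Cauchy--Schwarz,
\[
|\widehat{gV}(n,k)|\le\gamma_jv_k\qquad\text{for }n\in I_j,\ k\in\Z^2 .
\]
Each of the two sums in the statement is therefore bounded by
\[
\sum_j\gamma_j\Big(\sum_kW_{j,k}v_k^2\Big)^{1/2}
\le\Big(\sum_j\gamma_j^2\Big)^{1/2}\Big(\sum_kv_k^2\sum_jW_{j,k}\Big)^{1/2}.
\]
Here $W_{j,k}=\sum_{n\in I_j}\jb{n-|k|^2}^{2b-2}$ for the first sum, and
$W_{j,k}=\one_{I_j}(|k|^2)$ for the second. Since $b<1/2$, we have $\sum_jW_{j,k}\lesssim1$ in
both cases.
\end{proof}

We now define a periodic version of the Duhamel operator. Fix $\vartheta\in C^\infty(\T)$ with
$\vartheta(t)=t$ on $[0,1]$. Let $g_*(t)=i(\pi-t)$ on $[0,2\pi)$, whose Fourier series is
$\sum_{\mu\ne0}e^{i\mu t}/\mu$. For $f\in L^2(\T^3)$ put
\begin{equation}\label{eq:D}
\cR f=\sum_{n\ne|k|^2}\frac{\widehat f(n,k)}{n-|k|^2}\,e_{n,k},\qquad
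\cD f=\cR f-S(t)\cT(g_*f)-i\vartheta(t)S(t)\cT f .
\end{equation}
Testing on $f=e_{n,k}$ shows that, for $0\le t\le1$,
\begin{equation}\label{eq:duh}
\cD f(t)=-i\int_0^tS(t-t')f(t')\dd t'=-2\pi i\,S(t)\cT(\one_{[0,t]}f).
\end{equation}
The functions $\rho=1$, $g_*$ and $\one_{[0,t]}$ are uniformly bounded and satisfy
$|\widehat\rho(n)|\lesssim\jb n^{-1}$. For each of them, the $k$-th Fourier coefficient of
$\cT(\rho f)$ is bounded by a constant times
\begin{equation}\label{eq:trace}
\sum_n\jb{n-|k|^2}^{-1}|\widehat f(n,k)| .
\end{equation}
By Cauchy--Schwarz, $\cD$ thus extends to a bounded operator from $X^{-b}$ to
$X^{1-b}\subset C(\T;L^2)$. It satisfies $(i\partial_t+\Delta)\cD f=f$ on $(0,1)\times\T^2$ and
$\cD f(0)=0$. We measure forces by
\[
\|f\|_{\cZ}=\|\cD f\|_{\cX^b}+\sup_{0\le t\le1}\|\cD f(t)\|_{\cB}.
\]

\begin{lemma}\label{lem:duh}
For $f\in\cX^{-b}$, $V\in\cX^0$ and $g=g(t)\in L^\infty(\T)$,
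\[
\|f\|_{\cZ}\lesssim\|f\|_{\cX^{-b}},\qquad\|gV\|_{\cZ}\lesssim\|g\|_{L^2}\|V\|_{\cX^0}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:free}, \eqref{eq:D} and \eqref{eq:duh},
\[
\|f\|_{\cZ}\lesssim\|f\|_{\cX^{b-1}}+\sup_\rho\|\cT(\rho f)\|_{\cB},
\]
with $\rho$ as above. The second estimate follows by applying Lemma \ref{lem:rough} to each atom
of $V$, with the functions $g$ and $\rho g$.

For the first estimate, note that $b-1\le-b$. It remains to bound $\cT(\rho f)$ for an atom
$f=P_If$. Let $L=|I|$. The quantity \eqref{eq:trace} is at most
\[
\Big(\sum_{n\in I}\jb{n-|k|^2}^{2b-2}\Big)^{1/2}
\Big(\sum_n\jb{n-|k|^2}^{-2b}|\widehat f(n,k)|^2\Big)^{1/2}.
\]
The first factor is always $O(1)$, and it is at most $(L/N)^{1/2}$ when
$\operatorname{dist}(|k|^2,I)\ge N$. Split $\cT(\rho f)$ according to whether this distance is
less than $L$ or lies in $[N,2N)$ with $N=L,2L,4L,\dots$. The pieces are atoms with windows of
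length at most $3L$ and $5N$ respectively. Hence
\[
\|\cT(\rho f)\|_{\cB}\lesssim\sum_NN^r(L/N)^{1/2}\|f\|_{X^{-b}}\lesssim L^r\|f\|_{X^{-b}}.
\qedhere
\]
\end{proof}

As a consequence, nonresonant forces are negligible, however rough their profile.

\begin{lemma}\label{lem:nonres}
Let $g\in L^\infty(\T)$ and $\chi\in L^2(\T^2)$. Let $(n_M,k_M)\in\Z\times\Z^2$ be a sequence such
that $\big|n_M-|k_M+p|^2\big|\to\infty$ for each $p$ with $\widehat\chi(p)\ne0$. Then
\[
\|g(t)\chi(x)e_{n_M,k_M}\|_{\cZ}\to0\qquad\text{as }M\to\infty .
\]
\end{lemma}

\begin{proof}
The function $\chi e_{n_M,k_M}$ has a single time frequency. By Lemma \ref{lem:duh}, the norm in
question is $O(\|g\|_{L^2}\|\chi\|_{L^2})$, uniformly in $M$. Truncating the Fourier series of $g$
and $\chi$, we may therefore assume that $g=e^{-int}$ and $\chi=e^{ip\cdot x}$, with $p$ as in the
statement. In that case the first estimate of Lemma \ref{lem:duh} gives the bound
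$C\jb{n+n_M-|k_M+p|^2}^{-b}$, which tends to zero.
\end{proof}

\subsection{Construction of the control operator}

For real $g\in L^\infty(\T)$ set $\Gamma_g\varphi=\cT(g\one_FS(t)\varphi)$. This operator is
self-adjoint on $L^2(\T^2)$, with norm at most $\|g\|_{L^2}$. The operator of the Hilbert
uniqueness method is $\Gamma=\Gamma_{\one_{E_0}}$. Its quadratic form is
$\int_G|S(t)\varphi|^2$, so Proposition \ref{prop:obs} gives $c\le\Gamma\le1$ with
$c=c(\Sigma)>0$.

\begin{proposition}\label{prop:hum}
The operator $\Gamma$ is an isomorphism of $\cB$.
\end{proposition}

\begin{proof}
For an integer $D\ge1$, let $\cB_D$ denote $\cB$ with the equivalent norm in which only windows of
length at least $D$ are allowed. Lemma \ref{lem:rough} splits the image of an atom under
$\Gamma_g$ into atoms whose windows have the same length. Hence
\begin{equation}\label{eq:Gg}
\|\Gamma_g\|_{\cB_D\to\cB_D}\le C_0\|g\|_{L^2},
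\end{equation}
with $C_0$ independent of $D$. Put $C_1=\sum_{j\ge0}(2j+1)^r(1-c/2)^j$. Choose a real
trigonometric polynomial $g$ with
\[
\|\one_{E_0}-g\|_{L^2}\le\min\Big(\frac c2,\frac1{2C_0C_1}\Big),
\]
and let $D\ge1$ be a bound for its degree.

On $L^2$ we have $\|\mathrm{Id}-\Gamma_g\|\le1-c/2$. Moreover, $\Gamma_g$ changes the energy
$|k|^2$ by at most $D$. So $(\mathrm{Id}-\Gamma_g)^j$ maps an atom with a window of length
$L\ge D$ to an atom with a window of length $L+2jD\le(2j+1)L$. By the Neumann series, $\Gamma_g$
is invertible on $\cB_D$, and its inverse has norm at most $C_1$. By \eqref{eq:Gg},
$\|\Gamma-\Gamma_g\|_{\cB_D\to\cB_D}\le1/(2C_1)$. Hence $\Gamma$ is invertible on $\cB_D$ as well.
\end{proof}

We define the control operator by
\[
\cK\varphi=\frac1{2\pi i}\,\one_G\,S(t)\Gamma^{-1}\varphi .
\]
By \eqref{eq:duh}, \eqref{eq:free}, Lemma \ref{lem:duh} and Proposition \ref{prop:hum},
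\begin{equation}\label{eq:K}
\cD(\cK\varphi)(\tau)=-S(\tau)\varphi,\qquad
\|\cK\varphi\|_{\cZ}+\|\cK\varphi\|_{L^2}\lesssim\|\varphi\|_{\cB}.
\end{equation}

\section{Control of the nonlinear equation}\label{sec:nonlin}

We write $\cC(u)=\sigma|u|^2u$.

\subsection{Multilinear estimates}

Let $\cM$ be the Banach space of functions $w\in L^2(\T^3)$ for which
\[
\|w\|_{\cM}=\sup\{\|vw\|_{L^2}:\|v\|_{X^b}\le1\}<\infty .
\]
By duality and Cauchy--Schwarz,
\begin{equation}\label{eq:tri0}
\|f\|_{X^{-b}}\le\|v\|_{X^b}\|w_1\|_{\cM}\|w_2\|_{\cM}\qquad\text{whenever }|f|\le|vw_1w_2| .
\end{equation}
Let $\cU\subset\cM$ be defined like $\cX^\beta$ in Definition \ref{def:spaces}, with the norm of
$\cM$ in place of that of $X^\beta$.

\begin{lemma}\label{lem:tri}
We have $\|w\|_{\cM}\lesssim\|w\|_{\cX^b}$. Moreover,
\[
\|w_1w_2w_3\|_{\cX^{-b}}\lesssim\|w_1\|_{\cX^b}\|w_2\|_{Y_2}\|w_3\|_{Y_3},\qquad
Y_2,Y_3\in\{\cX^b,\cU\},
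\]
and the same bound holds if any of the factors on the left are conjugated.
\end{lemma}

\begin{proof}
Let $w=P_Iw$ and $L=|I|$. We first show that
\begin{equation}\label{eq:L4}
\|w\|_{L^4}\lesssim L^{r/2}\|w\|_{X^b}.
\end{equation}
Write $w=\sum_{\mu\in\Z}e^{-i\mu t}S(t)\varphi_\mu$. Then $\varphi_\mu=\Pi_{I-\mu}\varphi_\mu$ and
$\|w\|_{X^b}^2=\sum_\mu\jb\mu^{2b}\|\varphi_\mu\|_{L^2}^2$. By \eqref{eq:str} and Cauchy--Schwarz,
the terms with $|\mu|<L$ contribute at most $CL^{r/4}L^{1/2-b}\|w\|_{X^b}=CL^{r/2}\|w\|_{X^b}$.

For $N=L,2L,4L,\dots$, let $w_N$ be the sum of the terms with $N\le|\mu|<2N$. Its energies lie in
a window of length $5N$, and its time frequencies lie in $I$. By \eqref{eq:cluster} and
Bernstein's inequality in $t$,
\[
\|w_N\|_{L^4}\lesssim N^{\frac14+\frac r4}\|w_N\|_{L^4_tL^2_x}
\lesssim N^{\frac14+\frac r4}L^{\frac14}\|w_N\|_{L^2}
\lesssim N^{-\frac14+\frac r2}L^{\frac14}\|w\|_{X^b}.
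\]
Summing over $N$ proves \eqref{eq:L4}.

Now let $v\in X^b$ and $I_j=I+jL$. The products $(P_{I_j}v)w$ have time frequencies in the sets
$I_j+I$, which have bounded overlap. Hence
\[
\|vw\|_{L^2}^2\lesssim\sum_j\|P_{I_j}v\|_{L^4}^2\|w\|_{L^4}^2
\lesssim L^{2r}\|v\|_{X^b}^2\|w\|_{X^b}^2 .
\]
Thus $\|w\|_{\cM}\lesssim|I|^r\|w\|_{X^b}$, which gives the first assertion.

For the second, consider three atoms. Among those that come from $\cX^b$, let $v$ be one with the
longest window $I$. The product has its time frequencies in a window of length at most
$3|I|\prod|I'|$, where $I'$ runs over the windows of the atoms that come from $\cU$. Apply
\eqref{eq:tri0} with this $v$, and use the bound just proved for the other atoms from $\cX^b$.
Each atom then appears with exactly its own weight, and we sum over all triples of atoms.
\end{proof}

Tall but short pulses are small in $\cU$, as the next lemma shows.

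\begin{lemma}\label{lem:pulse}
Let $a:\T\to\C$ vanish outside an interval of length $\delta\le1$, and let its supremum norm and
total variation be at most $\nu$. Then, uniformly in $(n,k)$,
\[
\|a\,e_{n,k}\|_{\cU}\lesssim\nu\,\delta^{\frac25-r},\qquad
\|a\,e_{n,k}\|_{\cX^{-b}}\lesssim\nu\,\delta^{\frac45-r}.
\]
\end{lemma}

\begin{proof}
Since $b>2/5$, the Sobolev embedding in $t$ gives $X^b\subset L^{10}_tL^2_x\subset L^5_tL^2_x$. So,
for every bounded function $\tilde a$ of $t$,
\[
\|\tilde a\,e_{n,k}\|_{\cM}\lesssim\|\tilde a\|_{L^{5/2}},\qquad
\|\tilde a\,e_{n,k}\|_{X^{-b}}\lesssim\|\tilde a\|_{L^{5/4}}.
\]
For $p\in\{5/2,5/4\}$ we have $\|a\|_{L^p}\lesssim\nu\delta^{1/p}$ and
$\|a(\cdot+y)-a\|_{L^p}\lesssim\nu|y|^{1/p}$. The smooth Littlewood--Paley pieces $a_j$ of $a$,
$j\ge0$, therefore satisfy $\|a_j\|_{L^p}\lesssim\nu\min(\delta,2^{-j})^{1/p}$. The function
$a_je_{n,k}$ is an atom with a window of length $O(2^j)$. It remains to note that
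$\sum_j2^{jr}\min(\delta,2^{-j})^{1/p}\lesssim\delta^{1/p-r}$.
\end{proof}

\begin{definition}\label{def:sol}
A \emph{solution} of \eqref{eq:nls} on a compact interval $J$ is a distributional solution
$u\in C(J;L^2(\T^2))$ with the following property: $J$ is a finite union of intervals of length at
most one, on each of which $u$ agrees with an element of $X^b\cap\cM$.
\end{definition}

Taking $v=w$ in the definition of $\cM$ shows that $X^b\cap\cM\subset L^4$, so the cubic term is
well defined. The space $X^b\cap\cM$ is invariant under time translations and under
$u\mapsto\overline u(-t)$. Uniqueness is proved in Appendix \ref{app}.

\subsection{Removing the low frequencies}

We construct an approximate trajectory from any trigonometric polynomial to zero.

\begin{proposition}\label{prop:approx}
Let $Z=\sum_{j=1}^mz_je^{iq_j\cdot x}$ and $\eta>0$. There are $U\in X^b\cap\cU$ and
$f,R\in L^2(\T^3)$ such that $f=\one_Gf$, $U\in C([0,\tau];L^2)$,
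\begin{equation}\label{eq:approx}
(i\partial_t+\Delta)U=\cC(U)+f+R\ \text{ on }(0,\tau)\times\T^2,\qquad U(0)=Z,\quad U(\tau)=0,
\end{equation}
and $\|U\|_{\cU}+\|R\|_{\cZ}\le\eta$.
\end{proposition}

\begin{proof}
We use a small time $\delta\in(0,\tau)$ and a large integer $M$, chosen in this order. Implicit
constants may depend on $Z$, but not on $\delta$ or $M$.

\smallskip
\emph{The frequencies.} Let $\xi=(M,M^2)$ and $\xi^\perp=(-M^2,M)$. For $1\le j\le m$ put
\[
K_{j,1}=q_j+\xi,\quad K_{j,2}=q_j+\xi+\xi^\perp,\quad K_{j,3}=q_j+\xi^\perp,\qquad
\mathbf e_j=e_{K_{j,1}}+e_{K_{j,2}}+e_{K_{j,3}} .
\]
For $p\in\Z^2\setminus\{0\}$, each of $\xi\cdot p$, $\xi^\perp\cdot p$ and
$(\xi+\xi^\perp)\cdot p$ is a nonconstant polynomial in $M$. Hence, for each $K=K_{j,l}$,
\begin{equation}\label{eq:generic}
\big||K|^2-|K+p|^2\big|\to\infty\quad\text{as }M\to\infty,\qquad p\ne0 .
\end{equation}
A product $e_K\overline{e_{K'}}e_{K''}$ equals $e_{n,k}$ with $k=K-K'+K''$ and
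$n-|k|^2=-2(K-K')\cdot(K''-K')$. Consider the $27$ such products in $|\mathbf e_j|^2\mathbf e_j$.
The $15$ with $K'\in\{K,K''\}$ add up to $5\mathbf e_j$. The two with $K'=K_{j,2}$ and
$\{K,K''\}=\{K_{j,1},K_{j,3}\}$ equal $e_{q_j}$. In the other ten,
$(K-K')\cdot(K''-K')$ equals $|\xi|^2$ or $2|\xi|^2$. Thus
\begin{equation}\label{eq:rect}
|\mathbf e_j|^2\mathbf e_j=5\mathbf e_j+2e_{q_j}+\mathbf r_j,
\end{equation}
where $\mathbf r_j$ is a sum of ten characters $e_{n,k}$ with $\big|n-|k|^2\big|\ge2|\xi|^2$.

\smallskip
\emph{The amplitudes.} These do not depend on $M$. Since $E\cap(0,\delta)$ has positive measure, we
can choose density points $t_1<\dots<t_{2m+1}$ of $E$ in $(0,\delta)$. Let
$O_l\subset(0,\delta)$ be intervals centered at the points $t_l$, with a common radius at most
$\frac16\min_l(t_{l+1}-t_l)$. Set
\[
\theta_l(t)=\frac{|E\cap O_l\cap(0,t)|}{|E\cap O_l|},\qquad
\psi_j=\theta_{2j-1}-\theta_{2j},\qquad\theta=\theta_{2m+1}.
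\]
Each $\theta_l$ is Lipschitz and increases from $0$ to $1$, and $\theta_l'=0$ almost everywhere
outside $E_0$. Let $J_j$ be the convex hull of $O_{2j-1}\cup O_{2j}$, and let $\delta_j\le\delta$
be its length. The intervals $J_j$ are disjoint, and $\theta=0$ on them. The function $\psi_j$
takes values in $[0,1]$, vanishes outside $J_j$, and equals $1$ on at least half of $J_j$. Define
\[
A_j=\alpha_j\psi_j,\qquad B_j(t)=-i\sigma\int_0^t|A_j|^2A_j\dd t',
\]
where $\alpha_j\in\C$ is chosen so that $2B_j(\delta)=-z_j$. This is possible because
$\alpha\mapsto|\alpha|^2\alpha$ maps $\C$ onto $\C$. We have $|\alpha_j|\lesssim\delta_j^{-1/3}$.
On $[0,\delta]$, the supremum norm and the variation of $B_j$ equal $|z_j|/2$.

\smallskip
\emph{The trajectory.} For $0\le t<2\pi$ let $U=U_1+U_2$, where
\[
U_1=\sum_jA_j\mathbf e_j,\qquad
U_2=\sum_j\big((z_j+2B_j)e_{q_j}+5(1-\theta)B_j\mathbf e_j\big).
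\]
Then $U(0)=Z$, and $U(t)=0$ for $t\ge\delta$. All the amplitudes are Lipschitz on $[0,2\pi)$. They
have bounded variation on $\T$, so $U\in X^b$ because $b<1/2$. By Lemma \ref{lem:pulse},
\begin{equation}\label{eq:Usmall}
\|U\|_{\cU}\lesssim\sum_j\delta_j^{-\frac13}\delta_j^{\frac25-r}+\delta^{\frac25-r}
\lesssim\delta^{\frac1{15}-r}.
\end{equation}
Put $\beta_j=iA_j'-5i\theta'B_j$. This function is bounded and vanishes almost everywhere outside
$E_0$. Since $iB_j'=\sigma|A_j|^2A_j$ and $\theta A_j=0$,
\[
(i\partial_t+\Delta)U=\sum_j\beta_j\mathbf e_j+\sigma\sum_j|A_j|^2A_j(5\mathbf e_j+2e_{q_j}).
\]
As the $J_j$ are disjoint, \eqref{eq:rect} gives
$\cC(U_1)=\sigma\sum_j|A_j|^2A_j(5\mathbf e_j+2e_{q_j}+\mathbf r_j)$. Therefore \eqref{eq:approx}
holds with $f=|F|^{-1}\one_F\sum_j\beta_j\mathbf e_j$ and $R=R_1+R_2$, where
\[
R_1=\cC(U_1)-\cC(U),\qquad
R_2=\Big(1-\frac{\one_F}{|F|}\Big)\sum_j\beta_j\mathbf e_j-\sigma\sum_j|A_j|^2A_j\mathbf r_j .
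\]

\smallskip
\emph{The errors.} The function $R_1$ is a sum of $O(1)$ terms $a(t)e_{n,k}$. Up to sign, each $a$
is a product of three amplitudes or their conjugates, at most two of which come from $U_1$. If
$A_j$ occurs in it, then $a$ vanishes outside $J_j$, and its supremum norm and variation are
$O(\delta_j^{-2/3})$. Otherwise $a$ vanishes outside $[0,\delta]$, and both quantities are $O(1)$.
By Lemmas \ref{lem:duh} and \ref{lem:pulse},
\[
\|R_1\|_{\cZ}\lesssim\sum_j\delta_j^{-\frac23}\delta_j^{\frac45-r}+\delta^{\frac45-r}
\lesssim\delta^{\frac2{15}-r}.
\]
In view of \eqref{eq:Usmall} and $r<1/30$, we can fix $\delta$ so that
$\|U\|_{\cU}+\|R_1\|_{\cZ}\le\eta/2$ for every $M$.

The amplitudes are now fixed. The function $1-\one_F/|F|$ has mean zero. So Lemma
\ref{lem:nonres} applies to each term of the first sum in $R_2$, by \eqref{eq:generic}. It applies
with $\chi=1$ to each term of the second sum. Hence $\|R_2\|_{\cZ}\le\eta/2$ for large $M$.
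\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first correct an approximate trajectory. It is essential that the threshold below does not
depend on $Z$ or $f$.

\begin{proposition}\label{prop:correct}
There is $\eta>0$, depending only on the quantities in \eqref{eq:param}, with the following
property. Let $Z,U,f,R$ be as in Proposition \ref{prop:approx} for this $\eta$, and let
$\|u_0-Z\|_{\cB}\le\eta$. Then there is $h=\one_Gh$ with $\|h-f\|_{L^2}\lesssim1$ such that
\eqref{eq:nls} has a solution on $[0,\tau]$ with $u(0)=u_0$ and $u(\tau)=0$.
\end{proposition}

\begin{proof}
Let $w_0=u_0-Z$. For $w\in\cX^b$ define
\begin{gather*}
H(w)=\cC(U+w)-\cC(U)-R,\qquad\varphi(w)=w_0+S(-\tau)\big(\cD H(w)\big)(\tau),\\
\Psi(w)=S(t)w_0+\cD H(w)+\cD\cK\varphi(w).
\end{gather*}
The function $\Psi(w)$ is continuous in time with values in $L^2$. It equals $w_0$ at $t=0$, and it
vanishes at $t=\tau$ by \eqref{eq:K}.

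The difference $H(w)-H(w')$ is a finite sum of cubic terms. Up to conjugation, each has one factor
$w-w'$ and two factors among $U,w,w'$. Also $H(0)=-R$. By \eqref{eq:free}, \eqref{eq:K} and Lemmas
\ref{lem:duh} and \ref{lem:tri},
\begin{align*}
\|\Psi(0)\|_{\cX^b}&\le C_2\eta,\\
\|\Psi(w)-\Psi(w')\|_{\cX^b}&\le
C_2\big(\eta+\|w\|_{\cX^b}+\|w'\|_{\cX^b}\big)^2\|w-w'\|_{\cX^b},
\end{align*}
where $C_2$ depends only on the quantities in \eqref{eq:param}. Choose $\eta$ with
$C_2(1+4C_2)^2\eta^2\le1/2$. Then $\Psi$ is a contraction of the closed ball of radius $2C_2\eta$
in $\cX^b$. Let $w$ be its fixed point, and put
\[
u=U+w,\qquad h=f+\cK\varphi(w).
\]
On $(0,\tau)\times\T^2$ we have $(i\partial_t+\Delta)w=H(w)+\cK\varphi(w)$. Adding
\eqref{eq:approx} gives $(i\partial_t+\Delta)u=\cC(u)+h$. Moreover $u\in X^b\cap\cM$,
$u(0)=u_0$ and $u(\tau)=0$. The same estimates give $\|\varphi(w)\|_{\cB}\lesssim\eta$, and so
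$\|h-f\|_{L^2}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eta$ from Proposition \ref{prop:correct}. A bounded subset of $H^s$ is precompact in $\cB$.
It is therefore covered by finitely many balls of $\cB$ of radius $\eta$, centered at trigonometric
polynomials. Apply Proposition \ref{prop:approx} to each center, and then Proposition
\ref{prop:correct}. Every $u_0$ in the bounded set is steered to zero at time $\tau$ by a control
supported in $G$, and these controls are bounded in $L^2$.

The set $T-E$ satisfies the same hypotheses as $E$. So a control $\tilde h$ supported in
$((T-E)\cap[0,\tau])\times F$ steers $\overline{u_1}$ to zero along a solution $\tilde u$. On
$[T-\tau,T]$ put
\[
u(t)=\overline{\tilde u(T-t)},\qquad h(t)=\overline{\tilde h(T-t)} .
\]
This pair solves \eqref{eq:nls}, with $u(T-\tau)=0$ and $u(T)=u_1$. On $[\tau,T-\tau]$ take $u=0$
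and $h=0$. The three pieces form a solution on $[0,T]$, which is unique by Lemma \ref{lem:uniq}.
\end{proof}

\appendix
\section{Basic properties of solutions}\label{app}

\begin{lemma}\label{lem:uniq}
Two solutions of \eqref{eq:nls} with the same control and the same initial state coincide.
\end{lemma}

\begin{proof}
Let $u,u'$ be the two solutions. By continuity and translation in time, it suffices to show that
$u(0)=u'(0)$ implies $u=u'$ on $J=[0,\delta]$ for some $\delta>0$. We may assume that
$u,u'\in X^b\cap\cM$. Recall that indicator functions of intervals are uniformly bounded
multipliers of $H^\beta(\T)$, and hence of $X^\beta$, when $0\le\beta<1/2$.

Let $v=\one_J(u-u')\in X^b$ and $f=\one_J(\cC(u)-\cC(u'))$. Then $v=\one_J\cD f$. Since
$|f|\lesssim(|u|+|u'|)^2|v|$, \eqref{eq:tri0} gives $\|f\|_{X^{-b}}\le C\|v\|_{X^b}$, with $C$
independent of $\delta$. Fix $\beta\in(b,1/2)$. As $\cD$ maps $X^{-b}$ into
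$X^{1-b}\subset X^\beta\cap L^\infty_tL^2_x$, we get
\[
\|v\|_{X^\beta}\le C\|v\|_{X^b},\qquad\|v\|_{X^0}\le C\delta^{1/2}\|v\|_{X^b}.
\]
Interpolation yields $\|v\|_{X^b}\le C\delta^{(1-b/\beta)/2}\|v\|_{X^b}$. Hence $v=0$ for small
$\delta$.
\end{proof}

\begin{remark}
The free $H^s$ solutions of \cite{Bou93} are solutions in the sense of Definition \ref{def:sol}.
Locally in time they satisfy $S(-t)u\in H^\beta_tH^s_x$ for some $\beta>1/2$. After a smooth cutoff
in time, such a function lies in $X^b$ and equals $\sum_\mu e^{-i\mu t}S(t)\varphi_\mu$ with
$\sum_\mu\|\varphi_\mu\|_{H^s}<\infty$. The norm of $\cM$ depends only on the modulus of a
function, so this sum lies in $\cM$ by \eqref{eq:free} and Lemma \ref{lem:tri}.
\end{remark}

\begin{remark}\label{rem:loss}
The loss of regularity mentioned in the introduction already occurs for the linear equation with
$h=1$. Take disjoint intervals $J_j\subset[0,1]$ of length $2^{-j}$, $j\ge1$, and integers
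$N_j\ge e^{j^2}$. Put
\[
E=\bigcup_j\{t\in J_j:\cos(N_j^2t)>0\},\qquad
F=\bigcup_j\{x\in\T^2:x_1\in J_j,\ \cos(N_jx_1)>0\}.
\]
By the Riemann--Lebesgue lemma, the $N_j$ can be chosen successively so large that both
$|\widehat{\one_E}(N_j^2)|$ and $|\widehat{\one_F}(N_j,0)|$ are $\gtrsim2^{-j}$. The Fourier
coefficient of $\int_0^1S(-t)\one_{E\times F}\dd t$ at $k=(N_j,0)$ then has modulus
$\gtrsim4^{-j}$. So this function belongs to no $H^s$ with $s>0$. It does belong to $\cB$, by
Lemma \ref{lem:rough}.
\end{remark}

\end{document}
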